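\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\newcommand\abs[1]{\lvert #1\rvert}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem*{THMMAIN}{Theorem \ref{thm:main}}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cS{\mathcal S}
\newcommand\eps{\varepsilon}

\begin{document}
\title[Bounded rank-width in logarithmic space]
{Canonizing graphs of bounded rank-width\\ in logarithmic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A \emph{canonical labelling} numbers the vertices of each graph of a class so that isomorphic graphs receive the same adjacency matrix.

We prove that for each $k$, graphs of rank-width at most $k$ have a canonical labelling computable in deterministic logarithmic space. Hence isomorphism of graphs of bounded rank-width, or bounded clique-width, is complete for logarithmic space. The same space suffices to recognize graphs of rank-width at most $k$, to find rank-decompositions of width at most $12k+1$ for them, and to evaluate a fixed formula of counting monadic second-order logic on them.
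\end{abstract}
\keywords{rank-width, clique-width, graph isomorphism, logarithmic space, blocking sequence}
\maketitle

\section{Introduction}\label{sec:intro}
Graphs are finite, and have no loops or parallel edges. We write $n$ for the number of vertices of the input graph, and \emph{logspace} for deterministic space $O(\log n)$. A \emph{canonical labelling} for a class of graphs numbers the vertices of each member so that isomorphic members receive the same adjacency matrix. Our goal is to add an item to the following list.
\begin{itemize}
\item (Lindell \cite{Lindell})

Trees have a logspace canonical labelling.
\item (Datta, Limaye, Nimbhorkar, Thierauf, and Wagner \cite{DLNTW}; Elberfeld and Kawarabayashi \cite{EK})

Planar graphs, and more generally graphs of bounded genus, have a logspace canonical labelling.
\item (Gru\ss ien \cite{Grussien})

Cographs have a logspace canonical labelling.
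\item (Elberfeld, Jakoby, and Tantau \cite{EJT}; Elberfeld and Schweitzer \cite{ES})

Graphs of bounded tree-width can be recognized and decomposed in logspace, and they have a logspace canonical labelling.
\end{itemize}

We consider graphs of bounded \emph{rank-width}, a parameter of Oum and Seymour \cite{OS}. These are the graphs that can be taken apart recursively along cuts whose adjacency matrices have small rank over the binary field. A class has bounded rank-width if and only if it has bounded clique-width \cite{OS}. Cographs and classes of bounded tree-width are examples.

A polynomial-time isomorphism test for graphs of bounded rank-width was first found by Grohe and Schweitzer \cite{GS}, and a polynomial-time canonical labelling by Grohe and Neuen \cite{GN}. Levet, Rombach, and Sieger \cite{LRS} placed isomorphism in $\mathsf{TC}^1$ and canonical labelling in $\mathsf{TC}^2$. Das, Dasgupta, Enduri, and Reddy \cite{DDER} approximated bounded rank-width in $\mathsf{NC}$. Siebertz \cite{Siebertz} has recently obtained logically definable decompositions for bounded clique-width; such definitions quantify over vertex sets, and do not by themselves give a logspace algorithm. As far as we know, it has remained open whether the theorems of \cite{EJT} and \cite{ES} extend from tree-width to rank-width. Our main result extends the theorem of \cite{ES}.

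\begin{THMMAIN}
For every $k$, graphs of rank-width at most $k$ have a canonical labelling computable in logspace.
\end{THMMAIN}

In Section~\ref{sec:discussions} we deduce that isomorphism of these graphs is complete for logspace. There we also obtain logspace algorithms for recognition, for approximate decomposition, and for monadic second-order properties.

We start from an idea of Kwon and Oum \cite[Section 5]{KO}. The obstacle to separating two vertex sets by a cut of small rank is a \emph{blocking sequence} in the sense of Geelen \cite{Geelen}. In their work on unavoidable vertex-minors, Kwon and Oum used the fact that the inner vertices of a blocking sequence have only a few types of neighborhoods in the two sets. When a type repeats, they shorten the sequence by local complementation. For us the difficulty is that a blocking sequence is a \emph{directed} path, and directed reachability is not known to be in logspace. We use a repeated type to close a piece of the path into a directed cycle. That piece can then be replaced by one \emph{undirected} edge, and Reingold's theorem \cite{Reingold} applies.

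The proof has three parts.
\begin{enumerate}
\item We find minimum cuts of bounded rank in logspace, in arbitrary graphs (Section~\ref{sec:blocking}). With these we break every set of small cut-rank into pieces that can be stored in $O(\log n)$ bits (Section~\ref{sec:names}).
\item We find an isomorphism-invariant partition into \emph{atoms} that can be arranged along a path (Section~\ref{sec:atoms}). Any $m$ atoms can be isolated by making one of $m^{O(1)}$ choices (Section~\ref{sec:isolating}).
\item We isolate large atoms before small ones. Then the tree of all possible choices has polynomial size (Section~\ref{sec:main}), and Lindell's algorithm for this tree canonizes the graph (Section~\ref{sec:labelling}).
\end{enumerate}
Paying for a choice by a decrease in size is a principle taken from \cite{Lindell,ES}. Bounded sets of vertices were used to describe cuts in \cite{GS,GN}. Part (1) is close to work of Boja\'nczyk, Pilipczuk, Przybyszewski, Soko\l owski, and Stamoulis \cite{BPPSS}. They describe all cuts of bounded rank by directed reachability, and show that undirected connectivity suffices in classes of bounded VC-dimension.

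\section{Preliminaries}\label{sec:prelim}
Throughout, $G$ is a graph with vertex set $V$, and $M$ is its adjacency matrix over the binary field. We abbreviate $A\cup\{v\}$ to $A+v$. A set $Y$ \emph{splits} a set $D$ if both $D\cap Y$ and $D\setminus Y$ are nonempty.

\subsection{Cut-rank and rank-width}
The \emph{cut-rank} $\rho(Y)=\rho_G(Y)$ of $Y\subseteq V$ is the rank of $M[Y,V\setminus Y]$. It satisfies $\rho(Y)=\rho(V\setminus Y)$ and is submodular \cite{OS}:
\[\rho(X\cap Y)+\rho(X\cup Y)\le \rho(X)+\rho(Y).\]
In particular $X\cap Y$, $X\cup Y$, and $X\setminus Y$ have cut-rank at most $\rho(X)+\rho(Y)$. For all $Y,Z\subseteq V$ we have
\[\rho_{G[Z]}(Y\cap Z)\le\rho(Y)
\quad\text{and}\quad
\rho(Y\cap Z)\le\rho_{G[Z]}(Y\cap Z)+\rho(Z).\]
The \emph{classes} of $Z$ are the maximal sets of vertices of $Z$ with the same neighbors outside $Z$. There are at most $2^{\rho(Z)}$ of them. A \emph{base} of $Z$ is a pair $(R,C)$ with $R\subseteq Z$, $C\subseteq V\setminus Z$, and $\abs R=\abs C=\rho(Z)$, such that $M[R,C]$ is nonsingular. The empty matrix counts as nonsingular.

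A \emph{rank-decomposition} of $G$ is a subcubic tree whose leaves are the vertices of $G$. Every edge of the tree divides $V$ into two sets, and the \emph{width} is the largest cut-rank of such a set. The \emph{rank-width} of $G$ is the least width of a rank-decomposition, or $0$ if $n\le 1$. The usual choice of a balanced edge in a subcubic tree gives the following.

\begin{LEM}\label{lem:balanced}
If $G$ has rank-width at most $k$ and $W\subseteq V$ has at least two vertices, then some $Y\subseteq V$ satisfies $\rho(Y)\le k$ and $\abs W/3\le\abs{Y\cap W}\le 2\abs W/3$.
\end{LEM}

\subsection{Minimum cuts}
Let $A,B\subseteq V$ be disjoint. An \emph{$(A,B)$-cut} is a set $Y$ with $A\subseteq Y\subseteq V\setminus B$. Let $\kappa(A,B)$ be the least cut-rank of an $(A,B)$-cut, and call the cuts attaining it \emph{minimum}. If $Y$ is an $(A,B)$-cut and $Y'$ is a minimum one, then submodularity gives
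\begin{equation}\label{eq:uncross}
\rho(Y\cap Y')\le\rho(Y)\quad\text{and}\quad\rho(Y\cup Y')\le\rho(Y).
\end{equation}
So minimum cuts are closed under union and intersection. We write $L(A,B)$ for the smallest one. The largest one is $V\setminus L(B,A)$.

The \emph{blocks} of $(A,B)$ are the maximal nonempty subsets of $V\setminus(L(A,B)\cup L(B,A))$ that no minimum cut splits. They partition this set. If $v$ lies in a block, then $L(A+v,B)$ is the smallest minimum $(A,B)$-cut containing $v$. Its size is the \emph{height} of the block.

\begin{LEM}\label{lem:blocks}
For disjoint $A,B\subseteq V$ the following hold.
\begin{enumerate}[(i)]
\item A block containing $v$ equals $L(A+v,B)\cap L(B+v,A)$.
\item The union of $L(A,B)$, all blocks of height less than $h$, and any blocks of height $h$ is a minimum cut.
\item If $Y\subsetneq Z$ are minimum cuts, then $Z\setminus D$ is a minimum cut for some block $D\subseteq Z\setminus Y$.
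\end{enumerate}
\end{LEM}
\begin{proof}
A vertex $u$ lies in the intersection in (i) exactly when every minimum cut contains both or neither of $u,v$. Every other block contained in $L(A+v,B)$ has smaller height than the block of $v$. Hence the set in (ii) is a union of $L(A,B)$ and sets of the form $L(A+v,B)$. For (iii), let $D$ have maximum height in $Z\setminus Y$. Then $Z\setminus D$ is the union of $Y$ and the sets $L(A+v,B)$ with $v\in Z\setminus(Y\cup D)$.
\end{proof}

\subsection{Logspace algorithms}
The composition of a constant number of logspace algorithms runs in logspace. We use this freely, along with the next two theorems.

\begin{THM}[Reingold \cite{Reingold}]\label{thm:reingold}
One can decide in logspace whether two vertices of an undirected graph lie in the same component.
\end{THM}

\begin{THM}[Lindell \cite{Lindell}]\label{thm:lindell}
The isomorphism types of rooted trees, with node labels from a fixed finite set, have a linear order in which two given trees can be compared in logspace.
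\end{THM}

(Labels can be replaced by small attached trees, so this follows from the unlabelled case.) A construction is \emph{invariant} if every isomorphism between two inputs carries the output for one to the output for the other. An input may contain sets, or families of sets, besides the graph. Isomorphisms must then respect them.

\subsection{Schemes}
A \emph{layering} of a nonempty set $Z\subseteq V$ is a partition of $Z$ into nonempty \emph{parts}, which are grouped into a sequence of nonempty \emph{layers}. The parts in one layer are not ordered. Its \emph{width} is the largest cut-rank in $G$ of a set consisting of some parts of one layer and all parts of the earlier layers. In a layering of width $w$, every union of parts of one layer has cut-rank at most $2w$, as does every union of consecutive layers.

A \emph{scheme} on $Z$ records alternative ways to take $Z$ apart. It is a rooted tree in which \emph{set nodes} and \emph{layering nodes} alternate, as follows.
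\begin{enumerate}[(i)]
\item The root is a set node labelled $Z$.
\item Each child of a set node labelled $Y$ is labelled by a layering of $Y$.
\item A layering node has one child for each of its parts, labelled by that part.
\end{enumerate}
We often identify a node with its label. The \emph{width} of a scheme is the largest width of its layerings. Its \emph{depth} is the largest number of layering nodes on a path from the root. Its \emph{branching} is the largest number of children of a set node. A scheme is \emph{complete} if its root is $V$ and its leaves are singletons. For schemes, invariance means that each isomorphism of inputs induces an isomorphism of rooted trees compatible with the labels.

\section{Finding blocking sequences in logspace}\label{sec:blocking}
The following proposition needs no assumption on the rank-width of $G$.

\begin{PROP}\label{prop:cuts}
For every $k$ there is a logspace algorithm that, given $G$ and disjoint $A,B\subseteq V$, decides whether $\kappa(A,B)\le k$. If so, it computes $\kappa(A,B)$, $L(A,B)$, and the blocks of $(A,B)$ with their heights.
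\end{PROP}

Let $R,C\subseteq V$ be disjoint sets of size $r\le k$ with $M[R,C]$ nonsingular. Put
\[f(u,v)=M[u,C]\,M[R,C]^{-1}M[R,v].\]
Let $\Gamma=\Gamma(R,C)$ be the digraph on $V$ with an arc $uv$ whenever $u\ne v$ and $M[u,v]\ne f(u,v)$. By the rank formula for Schur complements,
\begin{equation}\label{eq:closed}
\text{an $(R,C)$-cut has cut-rank $r$ if and only if no arc of $\Gamma$ leaves it.}
\end{equation}
When $R\subseteq A$, $C\subseteq B$, and $M[A,B]$ has rank $r$, the inner vertices of a shortest path from $A$ to $B$ in $\Gamma$ form a blocking sequence for $(A,B)$.

The \emph{type} of a vertex is its set of neighbors in $R\cup C$. There are at most $4^k$ types. Since $M$ is symmetric, exactly one of $uv$ and $vu$ is an arc if and only if $f(u,v)\neq f(v,u)$. This condition depends only on the types of $u$ and $v$. Call an arc \emph{one-way} if its reverse is not an arc.

\begin{LEM}\label{lem:reach}
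For fixed $k$, reachability in $\Gamma(R,C)$ can be decided in logspace.
\end{LEM}
\begin{proof}
Number the types $1,\ldots,T$. Let $\Gamma_i$ be obtained from $\Gamma$ by deleting the one-way arcs whose heads have type greater than $i$. We construct reflexive relations $Q_0,\ldots,Q_T$ on $V$ such that
\begin{enumerate}[(a)]
\item if $(u,v)\in Q_i$, then $v$ is reachable from $u$ in $\Gamma$, and
\item if $v$ is reachable from $u$ in $\Gamma_i$, then $(u,v)\in Q_i$.
\end{enumerate}
Each relation is computed from the preceding one in logspace. Since $T\le 4^k$ and $\Gamma_T=\Gamma$, this proves the lemma.

The digraph $\Gamma_0$ is symmetric, so Theorem~\ref{thm:reingold} computes its reachability relation $Q_0$. Let $i\ge1$. A \emph{step} is an arc of $\Gamma$ or a pair in $Q_{i-1}$. Let $U$ be the undirected graph on $V$ in which two vertices are adjacent if each can be reached from the other in at most two steps. Put $(u,v)$ into $Q_i$ if there are $z,z'$ in one component of $U$ such that $z$ is reached from $u$ in at most two steps and $(z',v)\in Q_{i-1}$. Theorem~\ref{thm:reingold} computes $Q_i$. Clearly (a) holds, and $Q_{i-1}\subseteq Q_i$.

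For (b), take a shortest path from $u$ to $v$ in $\Gamma_i$. Let $y_1z_1,\ldots,y_mz_m$ be, in order, its one-way arcs with heads of type $i$. We may assume $m\ge1$. The pairs $(u,y_1)$, $(z_\ell,y_{\ell+1})$ for $\ell<m$, and $(z_m,v)$ belong to $Q_{i-1}$.

Let $\ell<m$. As $z_\ell$ and $z_{\ell+1}$ have the same type, exactly one of $y_\ell z_{\ell+1}$ and $z_{\ell+1}y_\ell$ is an arc of $\Gamma$. The first would belong to $\Gamma_i$ and would shorten the path. So the second is an arc. The sequences $z_\ell,y_{\ell+1},z_{\ell+1}$ and $z_{\ell+1},y_\ell,z_\ell$ now show that $z_\ell z_{\ell+1}$ is an edge of $U$. Taking $z=z_1$ and $z'=z_m$, we get $(u,v)\in Q_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cuts}]
By \eqref{eq:closed}, $\kappa(A,B)\le k$ if and only if, for some $(R,C)$ as above, no vertex of $B\cup C$ is reachable from $A\cup R$ in $\Gamma(R,C)$. Indeed, in one direction we take a base of a minimum cut, and in the other we take the set of reachable vertices. We try all pairs $(R,C)$ using Lemma~\ref{lem:reach}. Doing so for each smaller value of $k$ gives $\kappa(A,B)$. A vertex $v\notin A$ belongs to $L(A,B)$ exactly when $\kappa(A,B+v)>\kappa(A,B)$. Lemma~\ref{lem:blocks}(i) then gives the blocks and their heights.
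\end{proof}

From now on, $k\ge1$ is fixed and $G$ has rank-width at most $k$. All constants may depend on $k$.

\section{Obtaining sets with short names}\label{sec:names}
A recursion of depth $\log n$ cannot afford to recompute its current set from all earlier ones. So we must be able to store that set directly.

A set is \emph{basic} if it equals $L(A,B)$, computed in $G$, for some $A,B$ of size at most $18k$. A set is \emph{tame} if it is a Boolean combination of at most $36k+1+2^{6k+2}$ basic sets. The pairs $(A,B)$ and a truth table form a \emph{name} of the tame set. A name has $O(\log n)$ bits. Since $\kappa(A,B)\le\abs A$, tame sets have cut-rank at most a constant $w_0$, and Proposition~\ref{prop:cuts} recovers a tame set from a name. Conversely, we can find a name of a given tame set in logspace by trying all names.

\begin{PROP}\label{prop:tame}
For every $w$ there is $c$ with the following property. Given $G$ and a nonempty set $Z$ with $\rho(Z)\le w$, one can compute in logspace an invariant scheme on $Z$ whose leaves are tame and whose width, depth, and branching are at most $c$.
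\end{PROP}

It matters that the definition of tame does not depend on $w$. We first lower the cut-rank to $6k$, by an invariant version of the splitting step of Oum and Seymour \cite{OS}.

\subsection{Decreasing the cut-rank}
Consider disjoint unions $A_1,A_2$ of classes of $Z$ with $\kappa_{G[Z]}(A_1,A_2)\le k$. Put $Z_1=L_{G[Z]}(A_1,A_2)$ and $Z_2=Z\setminus Z_1$. If $\rho(Z_1),\rho(Z_2)<\rho(Z)$, we call $\{Z_1,Z_2\}$ a \emph{reduction} of $Z$. Both sets are then nonempty. When $\rho(Z)$ is bounded, so is the number of reductions, and they can be listed in logspace.

\begin{LEM}\label{lem:reduction}
Every set $Z$ with $\rho(Z)>6k$ has a reduction.
\end{LEM}
\begin{proof}
Let $r=\rho(Z)$ and let $(R,C)$ be a base of $Z$. By Lemma~\ref{lem:balanced}, there is a partition $(Y_1,Y_2)$ of $V$ with $\rho(Y_i)\le k$ and $\abs{C\cap Y_i}\le 2r/3$. Let $W_i$ be the span of the rows of $M[Z,V\setminus Z]$ indexed by $Z\cap Y_i$. The columns in $C$ span the column space, so $\dim W_i$ is the rank of $M[Z\cap Y_i,C]$. This is at most $2r/3+k$.

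Let $A_i$ be the set of vertices of $Z$ whose rows are not in $W_{3-i}$. It is a union of classes, and $A_i\subseteq Y_i$. Thus $\kappa_{G[Z]}(A_1,A_2)\le k$. The resulting set $Z_i$ avoids $A_{3-i}$, so its rows lie in $W_i$. Hence $\rho(Z_i)\le 2r/3+2k<r$.
\end{proof}

\subsection{Removing the top blocks}
There can be exponentially many sets of small cut-rank; consider the center of a star together with any set of leaves. The next lemma separates such loose pieces from the rest of the set.

\begin{LEM}\label{lem:top}
Given $G$ and a nonempty set $Z$ with $r=\rho(Z)\le 6k$, one can compute in logspace an invariant partition of $Z$ into tame sets, all of whose unions have cut-rank at most $2r^2+3r$.
\end{LEM}
\begin{proof}
If $(R,C)$ is a base of $Z$, then $Z$ is a minimum $(R,C)$-cut. A block $D\subseteq Z$ of $(R,C)$ is a \emph{top block} if $Z\setminus D$ is a minimum cut too. Deleting any union of top blocks from $Z$ leaves a minimum cut, so such a union has cut-rank at most $2r$.

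Call a subset of $Z$ \emph{light} if it contains less than half of each class of $Z$. Let $\cD$ be the family of all light sets that are top blocks for at least one base of $Z$. This family is invariant and can be computed in logspace. By Lemma~\ref{lem:blocks}(i), each member is an intersection of two basic sets.

We claim that the members of $\cD$ are disjoint. Let $D,D'\in\cD$. The set $Z\setminus(D\cup D')$ meets every class of $Z$, so its cut-rank is at least $r$. By submodularity, $\rho(Z\setminus(D\cap D'))\le r$. Hence $Z\setminus(D\cap D')$ is a minimum cut for the base that defines $D$, and does not split $D$. Likewise it does not split $D'$. So $D\cap D'=\emptyset$ or $D=D'$.

Our partition consists of $\cD$ and, if it is nonempty, the set $Z_0=Z\setminus\bigcup\cD$. To analyze it, fix one base $(R,C)$. Suppose that $D\in\cD$ avoids $R$. Then $Z\setminus D$ is a minimum $(R,C)$-cut, so $D$ contains a top block by Lemma~\ref{lem:blocks}(iii). That block is light, and so equals $D$ by the claim. Thus $\cD$ consists of the light top blocks of $(R,C)$ and at most $r$ further sets, each meeting $R$. Consequently unions of members of $\cD$ have cut-rank at most $2r+2r^2$, and their complements in $Z$ have cut-rank at most $3r+2r^2$.

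It remains to show that $Z_0$ is tame. Starting from $U=\emptyset$, add a top block to $U$ as long as some addition increases $\rho(U)$. At most $2r$ blocks are added. Let $Y$ be the smallest minimum $(R,C)$-cut containing $U$. Then $Y=L(A,C)$, where $A$ consists of $R$ and one vertex from each block in $U$. So $Y$ is basic.

Let $D$ be a top block outside $U$. Then $Y\subseteq Z\setminus D$, and therefore
\[\rho(Y\cup D)\le\rho(Y)+\rho(U\cup D)-\rho(U)\le r.\]
It follows that the union of $Y$ and all top blocks is a minimum cut. By Lemma~\ref{lem:blocks}(iii), this cut is $Z$.

Thus $Z_0$ is obtained from $Y$ by adding the top blocks that are not light, and then deleting the members of $\cD$ that lie in $U$ or meet $R$. At most two disjoint sets contain at least half of a given class, so at most $2^{r+1}$ blocks are added. At most $3r$ sets are deleted. Each of these sets is an intersection of two basic sets, so $Z_0$ is tame.
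\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tame}]
Give each set of cut-rank greater than $6k$ all its reductions as children, each viewed as a layering with one layer. After at most $w$ levels, all leaves have cut-rank at most $6k$. Finish with the partition from Lemma~\ref{lem:top}, again as a single layer.
\end{proof}

\section{Obtaining an invariant partition from balanced cuts}\label{sec:atoms}
We cannot select one balanced cut invariantly, so we use all of them at once. A partition of $X\subseteq V$ is \emph{$p$-linear} if its members can be ordered so that the union of each initial segment has cut-rank at most $p$ in $G[X]$.

\begin{PROP}\label{prop:atoms}
There are constants $p$ and $\gamma>0$ with the following property. Given $G$ and $X\subseteq V$ with $\abs X\ge2$, one can compute in logspace an invariant $p$-linear partition of $X$ into sets of size at most $(1-\gamma)\abs X$.
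\end{PROP}

The members of this partition are the \emph{atoms} of $X$. We do not compute an order of the atoms; we only need one to exist.

In this section all cuts and complements are taken in $G[X]$. Write $\lambda=\rho_{G[X]}$ and $N=\abs X$. Let $\eps_k=1/4$ and $\eps_{i-1}=\eps_i^2/8$ for $0\le i\le k$. Let
\[\cS_i=\{Y\subseteq X:\lambda(Y)\le i,\ \eps_iN\le\abs Y\le(1-\eps_i)N\}.\]
By Lemma~\ref{lem:balanced}, $\cS_k\neq\emptyset$. Let $j\ge0$ be least with $\cS_j\ne\emptyset$. We define the atoms to be the maximal sets that no member of $\cS_j$ splits. They form an invariant partition, and the size bound holds with $\gamma=\eps_0$. The next two lemmas complete the proof of Proposition~\ref{prop:atoms}.

\begin{LEM}
The atoms can be computed in logspace.
\end{LEM}
\begin{proof}
It is enough to decide, for $i\le k$ and distinct $u,v\in X$, whether some $Y\in\cS_i$ contains $u$ but not $v$. Try all disjoint sets $A\ni u$ and $B\ni v$ of size at most $i+2$ with $\kappa(A,B)\le i$. Starting from $L(A,B)$, add the blocks one at a time in order of height. By Lemma~\ref{lem:blocks}(ii), all the resulting sets are minimum cuts. Accept if one of them has size between $\eps_iN$ and $(1-\eps_i)N$.

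If we accept, then $Y$ exists. Conversely, suppose that $Y$ exists, with base $(R,C)$. Then $Y$ is a minimum cut for $(A,B)=(R+u,C+v)$. If a block has more than $N/2$ vertices, add one of its vertices to $A$ if the block lies in $Y$, and to $B$ otherwise. After this, $Y$ is still a minimum cut, and the large block is contained in $L(A,B)$ or $L(B,A)$. So all blocks now have size at most $N/2$. Our sequence of cuts runs from a subset of $Y$ to a superset of $Y$, and each step adds at most $N/2\le(1-2\eps_i)N$ vertices. Hence we accept.
\end{proof}

\begin{LEM}
The partition into atoms is $p$-linear for $p=(3^{4/\eps_0}+1)k$.
\end{LEM}
\begin{proof}
Put $\eps=\eps_j$, and call a set \emph{big} if it has at least $\eps^2N/8$ vertices. By the choice of $j$, a big set with a big complement has cut-rank at least $j$. Fix $U\in\cS_j$. We order the atoms in $U$ so that initial unions have cut-rank at most $3^{4/\eps}j$. The same argument applies to $X\setminus U$, and concatenating the two orders proves the lemma.

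Let $\cF$ be the family of unions of atoms $F\subseteq U$ with $\lambda(F)\le j$ and $\abs F\ge\eps N/2$. We need four facts.
\begin{enumerate}[(a)]
\item If $D\subseteq U$ is a union of at least two atoms, then some member of $\cF$ splits $D$.
\item If $F\in\cF$ and $D\subseteq U$, then $\lambda(D\cap F)\le\lambda(D)$.
\item If $F,F'\in\cF$ and $F\cap F'$ is big, then $F\cup F'\in\cF$.
\item Among any $4/\eps$ members of $\cF$, some two have a big intersection.
\end{enumerate}
For (a), some $Y\in\cS_j$ splits $D$. If $U\cap Y$ or $X\setminus(U\cup Y)$ has fewer than $\eps N/2$ vertices, then both $U\setminus Y$ and $Y\setminus U$ have more. So, replacing $Y$ by its complement if necessary, we may assume that $U\cap Y$ and $X\setminus(U\cup Y)$ have at least $\eps N/2$ vertices. Then $\lambda(U\cup Y)\ge j$, and submodularity gives $U\cap Y\in\cF$. Facts (b) and (c) follow from submodularity, because $\lambda(D\cup F)\ge j$ and $\lambda(F\cap F')\ge j$. If (d) failed for $q=4/\eps$ sets, then their union would have at least $q\eps N/2-\binom q2\eps^2N/8>N$ vertices.

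Let $D\subseteq U$ be a nonempty union of atoms. Let $\nu(D)$ be the largest size of a subfamily of $\cF$ whose members all split $D$ and in which no two members have a big intersection. We show, by induction on $\nu(D)$, that the atoms in $D$ have an order whose initial unions have cut-rank at most $3^{\nu(D)}\lambda(D)$. By (d), the case $D=U$ is what we need.

If $\nu(D)=0$, then $D$ is an atom by (a). Otherwise put $D_0=D$. While $D_{i-1}$ is not an atom, choose $F_i\in\cF$ splitting $D_{i-1}$ with $\abs{D_{i-1}\cap F_i}$ as large as possible. Put $D_i=D_{i-1}\cap F_i$ and $E_i=D_{i-1}\setminus F_i$. The process ends with an atom $D_m$. By (b), $\lambda(D_i)\le\lambda(D)$, and so $\lambda(E_i)\le2\lambda(D)$.

Suppose that $F\in\cF$ splits $E_i$. Then $F\cap F_i$ is not big, since otherwise $F\cup F_i$ would be a better choice than $F_i$ by (c). So $F_i$ can be added to any family witnessing $\nu(E_i)$, which gives $\nu(E_i)<\nu(D)$. List $D_m,E_m,\ldots,E_1$, ordering each $E_i$ by induction. Each nonempty initial union consists of some $D_i$ and an initial union of $E_i$. Its cut-rank is at most
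\[\lambda(D)+3^{\nu(D)-1}\cdot2\lambda(D)\le3^{\nu(D)}\lambda(D).\qedhere\]
\end{proof}

\section{Isolating prescribed atoms}\label{sec:isolating}
In the following proposition, the branching depends only on the number of sets that we wish to isolate. It does not depend on the size of the whole partition.

\begin{PROP}\label{prop:isolate}
Let $p$ be fixed. Suppose that we are given $G$, a set $Z\subseteq V$, and a family $\cH$ of $m\ge1$ members of a $p$-linear partition of $Z$. Then one can compute in logspace an invariant scheme on $Z$ such that
\begin{enumerate}[(i)]
\item its width is at most $4p+\rho(Z)$, its depth is at most $p+2$, and its branching is at most $m^2$, and
\item each leaf is contained in a member of $\cH$ or is disjoint from all of them.
\end{enumerate}
\end{PROP}
\begin{proof}
We take cuts in $G[Z]$ and write $\lambda=\rho_{G[Z]}$. A \emph{position} is a pair $(A,D)$ of disjoint subsets of $Z$ with $D\ne\emptyset$. For a position we write $B=Z\setminus(A\cup D)$. The position is \emph{final} if $D$ meets at most one member of $\cH$.

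A \emph{move} from $(A,D)$ is an ordered pair $(H,H')$ of distinct members of $\cH$, both meeting $D$, such that the sets
\[S=A\cup(D\cap H)\quad\text{and}\quad T=B\cup(D\cap H')\]
satisfy $\kappa(S,T)\le p$. A move defines a layering of $D$. The first layer has the single part $L(S,T)\setminus A$. Next come the blocks of $(S,T)$, with one layer for each height, in increasing order. The last layer has the single part $L(T,S)\setminus B$. Each part $D'$ gives a \emph{successor} $(A',D')$, where $A'$ is the union of $A$ and the layers before $D'$. By Lemma~\ref{lem:blocks}(ii), $A'$ is a minimum $(S,T)$-cut unless $D'$ is the first part. Similarly $A'\cup D'$ is one unless $D'$ is the last part.

A position is \emph{$d$-solvable} if it is final, or if $d\ge1$ and it has a move all of whose successors are $(d-1)$-solvable. For fixed $d$ this can be decided in logspace.

We claim that $(\emptyset,Z)$ is $(p+1)$-solvable. List $\cH$ as $H_1,\ldots,H_m$ in an order witnessing $p$-linearity. Write $H_{\le i}=H_1\cup\dots\cup H_i$ and $H_{>i}=H_{i+1}\cup\dots\cup H_m$. Call $(A,D)$ \emph{good} if, whenever $D$ meets both $H_{\le i}$ and $H_{>i}$, there is a set $Y_i$ with
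\[A\cup(D\cap H_{\le i})\subseteq Y_i\subseteq A\cup(D\setminus H_{>i})
\quad\text{and}\quad\lambda(Y_i)\le p.\]
The position $(\emptyset,Z)$ is good. Let $(A,D)$ be good and not final, and let $H_a$ and $H_b$ be the first and last members of $\cH$ that meet $D$. The set $Y_a$ shows that $(H_a,H_b)$ is a move. We call $\kappa(S,T)$ for this move the \emph{value} of $(A,D)$. Values lie in $\{0,\ldots,p\}$. So it suffices to show that each successor $(A',D')$ of this move is good, and has larger value unless it is final.

Suppose that $D'$ meets both $H_{\le i}$ and $H_{>i}$. Then $a\le i<b$, so $Y_i$ is an $(S,T)$-cut. Put $Y_i'=(Y_i\cup A')\cap(A'\cup D')$. If $D'$ is the first part, then taking the union changes nothing. If $D'$ is the last part, then taking the intersection changes nothing. In all other cases \eqref{eq:uncross} applies. Thus $\lambda(Y_i')\le p$, and $(A',D')$ is good.

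Now suppose that $(A',D')$ is not final, and let $Y$ be a cut attaining its value. If $D'$ is the first part, then $D'\supseteq D\cap H_a$, and $H_a$ is the first member of $\cH$ meeting $D'$. Otherwise $A'\supseteq S$. In both cases $S\subseteq Y$, and symmetrically $Y$ avoids $T$. But $Y$ splits $D'$, and no minimum $(S,T)$-cut splits a part. Hence $\lambda(Y)>\kappa(S,T)$. The claim follows.

We build the scheme from the position $(\emptyset,Z)$ with $d=p+1$. A $d$-solvable position $(A,D)$ gives a set node $D$. If the position is not final, the node has one child for every move whose successors are all $(d-1)$-solvable, and we continue from these successors with $d-1$. If it is final and some $H\in\cH$ splits $D$, the node has one child, the layering $(D\cap H,D\setminus H)$, whose parts are leaves. Otherwise the node is a leaf. This construction does not use the order of $\cH$, and it is invariant.

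Only the width remains to be checked. In every position reached, $\lambda(A)\le p$ and $\lambda(A\cup D)\le p$. So the sets that define the width of the layering of a move have $\lambda$-value at most $2p$. Also $\lambda(H)\le2p$ for $H\in\cH$, and hence $\lambda(D\cap H)\le4p$. Passing from $\lambda$ to $\rho$ adds at most $\rho(Z)$.
\end{proof}

\section{Obtaining a canonical labelling from a scheme}\label{sec:labelling}
A \emph{$K$-expression} is a rooted tree in which the children of each node are ordered. Each leaf carries a color in $\{1,\ldots,K\}$. Each inner node carries a map from colors to colors, and a symmetric relation on colors. The color of a leaf $v$ \emph{at} an ancestor $t$ is obtained from its own color by applying, from the bottom up, the maps of the nodes strictly between $v$ and $t$. The expression \emph{represents} $G$ if its leaves are the vertices of $G$, and two vertices are adjacent exactly when their colors at their lowest common ancestor are related there.

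\begin{PROP}\label{prop:expression}
Suppose that an invariant complete scheme of bounded width and depth $O(\log n)$ can be computed from $G$ in logspace. Then, for a constant $K$, one can compute in logspace a $K$-expression representing $G$ which, as an ordered labelled tree, depends only on the isomorphism type of $G$.
\end{PROP}

We need to describe the edges between the parts of a layer. A coloring like the one in the first paragraph of the next proof underlies the comparison of rank-depth and shrub-depth by DeVos, Kwon, and Oum \cite{DKO}. Here it has to be made invariant.

\begin{LEM}\label{lem:cells}
For every $w$ there is $K$ with the following property. Let $\cP$ be a partition of $Z\subseteq V$ such that every union of parts has cut-rank at most $w$. Then one can compute in logspace an invariant partition of $Z$ into at most $K$ \emph{cells} such that
\begin{enumerate}[(i)]
\item each cell lies in a class of $Z$, and each class of a part lies in a cell, and
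\item the adjacency of two vertices in different parts depends only on their cells.
\end{enumerate}
\end{LEM}
\begin{proof}
Let $P(v)$ be the part containing $v$. Choose a largest nonsingular matrix $M[R,C]$ with $R,C\subseteq Z$ such that no part meets both $R$ and $C$. Then $\abs R\le w$. Call $Z$ and the parts meeting $R\cup C$ \emph{special}. Color each $v\in Z$ by recording, for each special set $S$, whether $v\in S$ and which neighbors $v$ has on the other side of $(S,V\setminus S)$. There are at most $K_0=2^{(w+1)(2w+1)}$ colors. The color of $v$ determines its class in $Z$. Also, the colors of two vertices $u,v$ in different parts determine $M[u,v]$. This is clear if $P(u)$ or $P(v)$ is special. Otherwise $M[R+u,C+v]$ is singular, so $M[u,v]=M[u,C]\,M[R,C]^{-1}M[R,v]$.

For $u,v\in Z$, write $u\approx v$ if they have the same neighbors in $V\setminus(P(u)\cup P(v))$. Write $u\equiv v$ if $\{x:x\approx u\}=\{x:x\approx v\}$. This is an equivalence relation, and it implies $u\approx v$. Divide each $\equiv$-class that meets exactly two parts into its intersections with them, and leave the other $\equiv$-classes alone. The resulting sets are the cells. They are invariant, are computable in logspace, and satisfy (i).

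To count the cells, call a part \emph{exceptional} if it contains a color that occurs in at most two parts. There are at most $2K_0$ exceptional parts. The set of colors occurring in $Z\setminus(P(x)\cup P(u))$ depends only on which exceptional parts, if any, contain $x$ and $u$. Together with the colors of $x$ and $u$, this determines whether $x\approx u$. So $\equiv$ has at most $K_0(2K_0+1)$ classes, and we may take $K=2K_0(2K_0+1)$.

For (ii), let $u,u'$ share a cell and let $v,v'$ share a cell, with $P(u)\ne P(v)$ and $P(u')\ne P(v')$. If $P(u')\neq P(v)$, then $M[u,v]=M[u',v]=M[u',v']$. The case $P(u)\ne P(v')$ is symmetric. In the remaining case the cell of $u$ meets the two parts $P(u)=P(v')$ and $P(u')=P(v)$. It therefore contains a vertex $x$ of a third part, and
\[M[u,v]=M[x,v]=M[x,v']=M[u',v'].\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:expression}]
Let $w$ be the width of the scheme. We first replace each layering by a balanced tree of partitions, starting with the interval of all its layers. An interval consisting of one layer is partitioned into the parts of that layer. In a longer interval, find the first layer at which at least half of the vertices of the interval have appeared. Partition the interval into what precedes that layer, the layer itself, and what follows it, omitting empty sets. Continue with these intervals.

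An interval is stored as two indices, so this replacement runs in logspace. It is invariant. In each new partition, every union of parts has cut-rank at most $4w$. On a path from the root, each old layering gives at most two steps that do not halve the size of the set. So the depth is still $O(\log n)$.

Let $K$ be given by Lemma~\ref{lem:cells} for $4w$. We unfold the new scheme into a tree $T$. Its nodes are pairs $(Z,\alpha)$, where $Z$ is a set node and $\alpha\colon Z\to\{1,\ldots,K\}$ is constant on the classes of $Z$, and pairs $(\cP,\beta)$, as follows.
\begin{itemize}
\item The root is $(V,\alpha)$, where $\alpha$ is constantly $1$.
\item The children of $(Z,\alpha)$ are all pairs $(\cP,\beta)$ in which $\cP$ is a child of $Z$, and $\beta$ assigns distinct colors in $\{1,\ldots,K\}$ to the cells of $\cP$. We regard $\beta$ as a coloring of $Z$.
\item The children of $(\cP,\beta)$ are the pairs $(P,\beta|_P)$ for $P\in\cP$.
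\end{itemize}
The last rule is legitimate by Lemma~\ref{lem:cells}(i). Label a leaf $(\{v\},\alpha)$ by $\alpha(v)$. By Lemma~\ref{lem:cells}(i) again, for each child $(\cP,\beta)$ of $(Z,\alpha)$ there is a unique map $g$ on colors that satisfies $\alpha=g\circ\beta$ and fixes the colors not used by $\beta$. Label $(\cP,\beta)$ by $g$ and by the set of pairs $(\beta(u),\beta(v))$ with $u,v$ adjacent and in different parts.

A node of $T$ is specified by a node of the scheme and a bounded number of bits for each of its $O(\log n)$ ancestors. So $T$ can be computed in logspace. Its isomorphism type as a labelled rooted tree depends only on that of $G$.

Sort the children of every node by Theorem~\ref{thm:lindell}, breaking ties in any fixed way. The resulting ordered labelled tree depends only on the isomorphism type of $T$. At each inner node $(Z,\alpha)$, keep only the subtree of the first child, and put that child in the place of $(Z,\alpha)$. Now each vertex of $G$ occurs as exactly one leaf, and the color of $v$ at an ancestor $(\cP,\beta)$ is $\beta(v)$. By Lemma~\ref{lem:cells}(ii), we have a $K$-expression representing $G$.
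\end{proof}

\section{Main theorem}\label{sec:main}
\begin{THM}\label{thm:main}
For every $k$, graphs of rank-width at most $k$ have a canonical labelling computable in logspace.
\end{THM}

After Section~\ref{sec:labelling}, only the following is missing.

\begin{PROP}\label{prop:scheme}
Given a nonempty graph $G$ of rank-width at most $k$, one can compute in logspace an invariant complete scheme of bounded width and depth $O(\log n)$.
\end{PROP}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Propositions~\ref{prop:scheme} and~\ref{prop:expression}, and number the vertices in the left-to-right order of the leaves. The ordered labelled tree determines whether the $i$-th and $j$-th vertices are adjacent. So isomorphic graphs receive the same matrix.
\end{proof}

To prove Proposition~\ref{prop:scheme}, we keep using the atoms of one set $X$ until the current set lies inside a single atom. If the largest remaining piece of an atom has $\abs X/t$ vertices, we isolate all pieces with more than $\abs X/t^2$ vertices. This takes $t^{O(1)}$ choices, and it decreases a potential by a factor of at least $t$.

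\begin{proof}[Proof of Proposition~\ref{prop:scheme}]
Assume $n\ge2$, and let $p,\gamma$ be as in Proposition~\ref{prop:atoms}. A \emph{state} is a pair $(X,Z)$ of tame sets with $Z\subseteq X$ and $\abs Z\ge2$. We start in the state $(V,V)$; the set $V$ is tame because $L(\emptyset,\emptyset)=\emptyset$.

\medskip\noindent\emph{One round.}
In a state $(X,Z)$, let $\cQ$ consist of the nonempty intersections of $Z$ with the atoms of $X$. It is a $p$-linear partition of $Z$. Let $a$ be the largest size of a member of $\cQ$, and put
\[t=\abs X/a\ge1/(1-\gamma),\qquad \mu(X,Z)=a\abs X.\]
Let $\cH$ consist of the members of $\cQ$ with more than $a/t=\abs X/t^2$ vertices. Then $1\le\abs\cH\le t^2$.

Take the scheme of Proposition~\ref{prop:isolate} for $Z$ and $\cH$. As $\rho(Z)\le w_0$, its leaves have cut-rank at most $2(4p+w_0)$. Extend it at each leaf by the scheme of Proposition~\ref{prop:tame}. The result is the \emph{round} of $(X,Z)$. It is an invariant scheme on $Z$, computable in logspace from $G$, $X$, and $Z$. For a constant $c$, its width and depth are at most $c$, and its branching is at most $ct^4$. Each of its leaves $Z'$ is tame, and either lies in a member of $\cH$ or avoids all of them.

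If $\abs{Z'}=1$, we stop at $Z'$. Otherwise we attach at $Z'$ the round of a new state. The new state is $(Z',Z')$ if $Z'$ lies in one atom of $X$, and $(X,Z')$ if it does not.

\medskip\noindent\emph{The potential.}
In the first case $\abs{Z'}\le a$, so the new value of $\mu$ is at most $a^2$. In the second case $Z'$ avoids all members of $\cH$. The new value of $a$ is then at most $a/t$, and the new value of $\mu$ is again at most $\abs Xa/t=a^2$. Note that $\mu(X,Z)/t=a^2\ge1$, and that initially $\mu\le n^2$. Hence the values $t_1,\ldots,t_\ell$ in successive rounds along any path from the root satisfy
\begin{equation}\label{eq:product}
t_1t_2\cdots t_\ell\le n^2.
\end{equation}
Since $t_i\ge1/(1-\gamma)$, we have $\ell=O(\log n)$. So the construction ends with a complete scheme of width at most $c$ and depth $O(\log n)$. Each round depends on the sets $X$ and $Z$ but not on their names, so the scheme is invariant.

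\medskip\noindent\emph{The space bound.}
Number the children of a set node in the order in which the algorithm for its round outputs them. Number the children of a layering node in order of decreasing size, breaking ties by the input order of their first vertices. The \emph{address} of a node is the sequence of these numbers on the path from the root.

By \eqref{eq:product}, the product of the numbers chosen at set nodes is at most
\[\prod_{i=1}^\ell(ct_i^4)^c=n^{O(1)}.\]
The $i$-th part of a layering of a set $Y$ has at most $\abs Y/i$ vertices. So the product of the numbers chosen at layering nodes is at most $n$. An address has $O(\log n)$ entries, and a positive integer $i$ has a self-delimiting code of length at most $2\log_2i+1$. Thus every address fits in $O(\log n)$ bits.

Given an address, we follow it from the root, storing only our place in the address and names for the two sets of the current state. Within a round we use the logspace algorithm for that round. On reaching a leaf $Z'$ of the round, we find a name for $Z'$, determine the next state, and discard the old state. So all rounds reuse the same space. In this way we can test in logspace whether a string is an address, and compute the label of its node. Running through all strings of the required length, we output the whole scheme.
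\end{proof}

\section{Discussions}\label{sec:discussions}
\subsection{Completeness}
Trees have rank-width at most $1$. Jenner, K\"obler, McKenzie, and Tor\'an \cite{JKMT} proved that isomorphism of trees, given by their edge lists, is hard for logspace. So Theorem~\ref{thm:main} determines the complexity of the isomorphism problem.

\begin{COR}
For every $k\ge1$, isomorphism of graphs of rank-width at most $k$ is complete for deterministic logarithmic space.
\end{COR}

\subsection{Monadic second-order properties}
A \emph{CMSO formula} is a formula of monadic second-order logic over the adjacency relation that may also test the sizes of sets modulo constants. We obtain a logspace counterpart of the theorem of Courcelle, Makowsky, and Rotics \cite{CMR}, with no decomposition supplied in the input.

\begin{COR}\label{cor:cmso}
Fix $k$ and a CMSO formula $\varphi(S)$. There is a logspace algorithm that decides whether an arbitrary graph $G$ has rank-width at most $k$. If so, it outputs for each $i$ the number of sets $S$ of size $i$ that satisfy $\varphi$ in $G$.
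\end{COR}
\begin{proof}
Run the algorithm that computes a $K$-expression, and stop it if it exceeds the space or time needed on graphs of rank-width at most $k$. Check in logspace that the output is a $K$-expression representing $G$. If not, then the rank-width of $G$ exceeds $k$.

Otherwise view the expression as a structure with its labels, its parent relation, and its next-sibling relation. This structure has bounded tree-width. The adjacency relation of $G$ and the order of the leaves are definable in it in monadic second-order logic, and hence so is modular counting of leaves. Thus CMSO formulas on $G$ translate to monadic second-order formulas on the expression. Elberfeld, Jakoby, and Tantau \cite{EJT} proved that for a fixed such formula, on structures of bounded tree-width, the number of solutions of each size can be computed in logspace. Finally, by Courcelle and Oum \cite{CO}, having rank-width at most $k$ is expressed by a CMSO sentence, which we evaluate in the same way.
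\end{proof}

\subsection{Narrower decompositions}
The width of our invariant scheme grows very quickly with $k$. If invariance is not required, then a linear bound is possible.

\begin{PROP}
For every $k\ge1$, a rank-decomposition of width at most $12k+1$ of a graph of rank-width at most $k$ can be computed in logspace.
\end{PROP}
\begin{proof}
We repeatedly divide sets in two, making every choice by the input order. The current set $Z$ is either $V$, or a block of a pair $(R,C)$ with $\abs R=\abs C\le6k$. So $Z$ is tame, and $\rho(Z)\le12k$ by Lemma~\ref{lem:blocks}(ii). If $\abs Z\ge2$, split off one vertex. Then apply Lemma~\ref{lem:reduction}, to depth at most $6k+1$, until all pieces have cut-rank at most $6k$.

For each piece $Y$, choose a base $(R,C)$. We have $L(R,C)=R$, because $\rho(R)\le\abs R$. List the vertices of $R$, and then the blocks inside $Y$ in order of height. Each initial union is a subset of $R$ or an intersection of $Y$ with a minimum cut, so its cut-rank is at most $6k$. Take $Y$ apart by repeatedly splitting off the last item, and continue with each block.

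This gives a binary tree of sets of cut-rank at most $12k+1$ whose leaves are singletons. For each vertex $v$ we can list the sets containing $v$ in logspace, since only a name of the current block has to be kept. Removing repetitions and ordering the sets by inclusion gives the tree.
\end{proof}

Corollary~\ref{cor:cmso} decides exactly whether the rank-width is at most $k$, but we have not constructed a decomposition of optimum width in logspace. Nor have we tried to reduce the dependence on $k$ of the constant in the space bound.

\end{document}
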